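\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{main}{Main Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{THE WEYL REMAINDER OF ALMOST EVERY LIOUVILLE TORUS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we determine the exponent of the remainder in Weyl's law for almost every Liouville metric on the 2-torus. When eigenvalues are counted up to $\lambda^2$, the remainder is $O(\lambda^{1/2+\eps})$ for every $\eps>0$, and it is not $o(\lambda^{1/2})$. This is the analogue, for these integrable systems, of Hardy's conjecture on the circle problem. The exponent previously known was $2/3$.

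The metrics may be smooth or analytic and may have any number of hyperbolic closed geodesics. No twist condition is needed. The main tool is an almost sure estimate for lattice points under a random curve, which may have inflection points and the logarithmic singularities of action integrals.
\end{abstract}

\noindent{\bf Mathematical classification}: 35P20 - 58J50 - 81Q20 - 37J35 - 11P21

\section*{Introduction}

In this paper, we use Bohr-Sommerfeld rules to count the eigenvalues of an integrable Laplacian with the best possible exponent in the error term. For a closed surface $(S,g)$, let $\cN(\lambda)$ be the number of eigenvalues of $\Delta_g$ in $[0,\lambda^2]$, and put
\[
\cR(\lambda)=\cN(\lambda)-\frac{{\rm Area}(S,g)}{4\pi}\lambda^2 .
\]
For integrable systems with two degrees of freedom, the Bohr-Sommerfeld rules make $\cN(\lambda)$ a number of lattice points in a dilated plane domain. In this way Colin de Verdi\`ere \cite{CdV80} obtained $\cR(\lambda)=O(\lambda^{2/3})$ for generic convex surfaces of revolution. The rules near hyperbolic separatrices were described by Colin de Verdi\`ere and Parisse \cite{CP} in one degree of freedom, and by Colin de Verdi\`ere and V\~u Ng\d{o}c \cite{CV} in two. The first example of \cite{CV} is a Liouville metric.

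We will consider the Liouville metrics on $\T^2$, where $\T=\R/2\pi\Z$:
\begin{equation}\label{metric}
g=\big(U(x)+V(y)\big)\big(\varphi(x)^2dx^2+\chi(y)^2dy^2\big),
\qquad U+V>0,\quad \varphi,\chi>0 .
\end{equation}
Liouville metrics are conjectured to be the only integrable metrics on the torus (see \cite{HKLV}). Kosygin, Minasov and Sinai \cite{KMS} and Bleher, Kosygin and Sinai \cite{BKS} studied $\lambda^{-1/2}\cR(\lambda)$ for generic Liouville tori, and showed that it is almost periodic in the sense of Besicovitch. So $\lambda^{1/2}$ is the typical size of the remainder. The best bound we know that holds for \emph{all} $\lambda$ is Lapointe's $O(\lambda^{2/3})$, under non-degeneracy conditions \cite{La}.

The same gap appears for the flat square torus, where $\cR$ is the error term of the Gauss circle problem. Hardy conjectured that it is $O(\lambda^{1/2+\eps})$. The best exponents known to us are Huxley's $131/208$ for smooth strictly convex curves \cite{Hu} and Li and Yang's $0.6289\dots$ for the circle \cite{LY}. The exponent $1/2$ is known in mean square, over translations \cite{Ke} or over flat tori \cite{PT}; see \cite{Sc} for a recent account of randomized lattice point counts. Such averages do not control all large $\lambda$ for one fixed metric.

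We prove the conjectured bound for almost every metric. Let $\cX$ be $C^\infty(\T)$ or $C^\infty([0,1])$. By a \emph{random element} of $\cX$ we mean a series
\[
f=f_0+\sum_{k\ge1}s_kf_k
\]
that converges almost surely in $\cX$. Here $f_0\in\cX$ is arbitrary, the $f_k$ $(k\geq1)$ are linearly independent and have dense span, and the $s_k$ are independent real random variables with densities. The terms may decay as fast as one likes.

\begin{main}
Let $U,V$ be any Morse functions on $\T$ with $U(x)+V(y)>0$. Let $\varphi,\chi$ be independent random elements of $C^\infty(\T)$. Almost surely, if $\varphi$ and $\chi$ are positive, the metric \eqref{metric} satisfies
\[
\cR(\lambda)=O(\lambda^{1/2+\eps})\quad\text{for every }\eps>0,
\qquad\text{and}\qquad
\limsup_{\lambda\to\infty}\lambda^{-1/2}|\cR(\lambda)|>0 .
\]
\end{main}

The new part is the upper bound. It rests on Theorem \ref{saw}, an estimate for lattice points under a random curve, whose proof goes as follows. Suppose that the error coming from some arc is large. Either it comes from a few sub-arcs, and we pass to one of them, or it comes from many separated sub-arcs. Separated sub-arcs can be moved independently by changing Taylor coefficients of the curve. The second event is therefore rare enough to be excluded for all large $\lambda$ at once. The descent stops when van der Corput's estimate gives $\lambda^{1/2}$. At a separatrix the argument needs more free coefficients, and the logarithmic terms of the action supply them.

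Several ideas are borrowed. The dichotomy is that of Bourgain and Guth \cite{BG}. The Vandermonde argument for separated variables comes from Vinogradov's mean value method, and Proposition \ref{mean} is a multilinear relative of Kendall's estimate \cite{Ke}. Random curves, of low regularity, were used by Sinai \cite{Si} and Major \cite{Ma} to study level statistics. Diophantine conditions at inflection points appear in \cite{CdV77}. The passage from Liouville tori to lattice points follows \cite{KMS}, and the lower bound is a standard use of the trace formula.

Section 1 describes the action integrals, Section 2 proves the lattice point estimate, and Section 3 proves the Main Theorem. Section 4 gives examples and says which cases remain open.

\section{Classics}

This section collects two facts about the geodesic flow of \eqref{metric}:
\begin{itemize}
\item the form of the actions at every level, critical or not, and their dependence on $\varphi$ (Proposition \ref{branch});
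\item the almost sure simplicity of one length (Lemma \ref{length}).
\end{itemize}

\subsection{Notations}

We write $\psi(t)=t-\lfloor t\rfloor-\frac12$ and $e(t)=\exp(2\pi it)$. The distance from $t$ to $\Z$ is $\|t\|$. The notation $A\lesssim B$ means $A=O(B)$.

The unit cotangent bundle is the union of the invariant sets
\[
p_x^2=\varphi^2(U-c),\qquad p_y^2=\chi^2(V+c).
\]
A \emph{$U$-well} at the level $c$ is a component $W$ of $\{U>c\}$. A \emph{$V$-well} is a component $W'$ of $\{V>-c\}$. The actions are
\[
Y_W(c)=\int_W\sqrt{U-c}\;\varphi\,dx,\qquad X_{W'}(c)=\int_{W'}\sqrt{V+c}\;\chi\,dy ,
\]
and $Y(c)$, $X(c)$ denote their sums over all wells.

The interval $(-\min V,\min U)$ is not empty, and on it both wells are the whole circle. For $c>-\min V$ the function $X$ is smooth with $X'>0$. There we use the coordinate $\xi=X(c)/2\pi$, and write $c(\xi)$ for its inverse. The local minima of $U$ and $V$ give the hyperbolic closed geodesics.

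\subsection{The actions}

\begin{defi}\label{defbranch}
A \emph{branch} over a compact interval $\Omega$ is a continuous linear map $f\mapsto F_f$ from $\cX$ to $C(\Omega)$, with $F_f$ smooth in the interior of $\Omega$, that has the following property. At every $\xi_*\in\Omega$, and on each side of $\xi_*$ in $\Omega$, one of two descriptions holds in the variable $z=|\xi-\xi_*|$.
\begin{itemize}
\item[(I)] $F_f=b_f(z)$. For every $k$, each polynomial of degree $\le k$ vanishing at $0$ is the $k$-jet at $0$ of some $b_f$.
\item[(II)] $F_f=b_f(z)+z\,a_f(z)\log z$. For every $k$, each pair of polynomials of degree $\le k$ is the $k$-jet at $0$ of some $(a_f,b_f)$.
\end{itemize}
In both cases $a_f,b_f$ are smooth up to $z=0$, and their Taylor coefficients at $0$ depend continuously on $f$.
\end{defi}

\begin{prop}\label{branch}
Fix $\chi>0$. Let $[c',c'']\subset(-\min V,\infty)$ have no critical value of $U$ in its interior. Let $W(c)$, $c'<c<c''$, be a continuous family of $U$-wells. Then $Y_{W(c)}(c)$, as a function of $\xi$ depending linearly on $\varphi$, is a branch.
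\end{prop}

\begin{proof}
Conditions (I) and (II) are invariant under smooth changes of the variable $z$, so we may take $z=|c-c_*|$. Let $W_*$ be the limit of $\overline{W(c)}$ as $z\to0$.

Suppose first that $W_*$ is a point. In a Morse coordinate $U=c_*-t^2$, with $\varphi\,dx=\tilde\varphi\,dt$, the action is
\[
z\int_{-1}^1\sqrt{1-t^2}\;\tilde\varphi(\sqrt z\,t)\,dt .
\]
This is smooth in $z$, and $\tilde\varphi=t^{2k}$ gives a positive multiple of $z^{k+1}$. So (I) holds.

Otherwise $W_*$ contains an interval on which $U>c_*$ and $U'\ne0$. For $\varphi$ supported in that interval, the action is smooth at $c_*$. Its derivatives there are non-zero multiples of $\int(U-c_*)^{1/2-j}\varphi\,dx$, $j\ge0$. These linear forms are independent, so every smooth jet is attained. If $W_*$ has no critical point at the level $c_*$, the action is smooth for all $\varphi$, as one sees by using $U$ as a coordinate near the turning points. So (I) holds again.

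In the remaining case the critical points in question are local minima. In a Morse coordinate $U=c_*+t^2$, their contributions have the form
\[
\int_\R\sqrt{t^2+z}\;\tilde\varphi\,dt\qquad\text{or}\qquad\int_{t>\sqrt z}\sqrt{t^2-z}\;\tilde\varphi\,dt ,
\]
with $\tilde\varphi$ compactly supported. The odd part of $\tilde\varphi$ contributes $0$ to the first integral and a smooth function to the second. The even part gives the classical form $b(z)+za(z)\log z$, with Taylor coefficients continuous in $\tilde\varphi$. If $\tilde\varphi=t^{2k}$ near $0$, then $a$ is a non-zero multiple of $z^k$. Indeed, the logarithm comes from the term in $1/t$ of $t^{2k+1}(1\pm z/t^2)^{1/2}$, whose coefficient is $\binom{1/2}{k+1}(\pm z)^{k+1}$. Thus every jet of $a$ is attained. The previous paragraph lets us adjust the jet of $b$ without changing $a$. So (II) holds.
\end{proof}

\subsection{A simple length}

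On $(-\min V,\min U)$ we have $(X+Y)''<0$, and $(X+Y)'$ decreases from $+\infty$ to $-\infty$. Let $c_1$ be the critical point of $X+Y$, and put $\ell=X(c_1)+Y(c_1)$. The level $c_1$ consists of four tori, filled by closed geodesics of length $\ell$.

\begin{lemm}\label{length}
Almost surely, there is no other closed geodesic of length $\ell$.
\end{lemm}

\begin{proof}
The differential of $\ell$ with respect to $(\varphi,\chi)$ is integration against $(\sqrt{U-c_1},\sqrt{V+c_1})$. A closed geodesic $x={\rm const}$, at a critical point of $U$, has a length independent of $\varphi$. So almost surely no iterate of it has length $\ell$. The same holds for $y={\rm const}$.

Any other closed geodesic lies on a regular torus, and crosses wells $W$ and $W'$ respectively $p$ and $q$ times. Its level $c$ is a critical point of $pY_W+qX_{W'}$, and its length is the critical value. Put $\Gamma=pY_W(c)+qX_{W'}(c)-\ell$. The differential of $\Gamma$ with respect to $(\varphi,\chi)$ is integration against
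\[
\big(p1_W\sqrt{U-c}-\sqrt{U-c_1},\ \ q1_{W'}\sqrt{V+c}-\sqrt{V+c_1}\big).
\]
It vanishes only if $p=q=1$ and $c=c_1$. In all other cases it is non-zero in the direction of one of the random coefficients. Apply Sard's theorem in the first $D$ coefficients of $\varphi$ and $\chi$, for every $D$. It shows that almost surely $\Gamma=\partial_c\Gamma=0$ has no solution in these cases. There are only countably many choices of $p,q$ and of families of wells.
\end{proof}

\section{Sawtooth sums}

This section is devoted to the following estimate, which does not involve any spectral theory.

\begin{theo}\label{saw}
Let $F$ be a branch over $\Omega$, let $f$ be a random element of $\cX$, and let $(\beta_N)$ be a sequence of real numbers. Almost surely, for every $\eps>0$ there is $C$ such that
\[
\Big|\sum_{m\in\Z\cap\lambda J}\psi\big(\lambda F_f(m/\lambda)+\beta_N\big)\Big|\le C\lambda^{1/2+\eps}
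\]
for all integers $N\ge1$, all $\lambda\in[N,N+1]$ and all intervals $J\subset\Omega$.
\end{theo}

Fix $0<\eps<1/10$. Put $\eta=\eps/3$ and $R=\lceil1/\eps\rceil+1$, and choose an integer $M$ with $M^\eta\ge4R$. We will prove the bound with exponent $1/2+2\eps$. By compactness, it suffices to fix a point $\xi_*$ and a side of it, and to treat $J\subset\{z\le2z_0\}$ for some $z_0>0$ that does not depend on $f$.

We use two standard estimates for a real $C^2$ function $\Phi$ on an interval of length $\Lambda\geq1$ (see \cite[Ch.~2]{GK}).
\begin{itemize}
\item[(A)] Suppose $\|\Phi'\|\ge\theta$, and that either $\Phi'$ is monotone or $\int|\Phi''|\lesssim\theta$. Then $\sum e(\Phi(m))=O(1/\theta)$.
\item[(B)] Suppose $\theta\le|\Phi''|\lesssim\theta$. Then $\sum e(\Phi(m))=O(\Lambda\theta^{1/2}+\theta^{-1/2})$.
\end{itemize}
Both cases of (A) follow by summation by parts.

\subsection{Local perturbations}

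The \emph{zones} are the intervals $Z_\rho=\{\rho<z\le2\rho\}$, with $\rho=z_0,z_0/2,z_0/4,\dots$ If $I\subset Z_\rho$ is an interval of length $\delta$, we write $2I$ for the concentric interval of length $2\delta$, and put
\[
\delta_*=\delta\quad\text{in case (I)},\qquad \delta_*=\delta/\sqrt\rho\quad\text{in case (II)}.
\]
Thus $\delta\le\delta_*\le1$. We parametrize $2I$ by $z=z_I+\delta y$, $|y|\le1$.

\begin{lemm}\label{local}
There are $D$ and $0<z_0<1/2$ with the following property. For every interval $I\subset Z_\rho$ of length $\delta\le\rho/2$, there are $p_0,\dots,p_{2R-1}$ in $\cV={\rm span}(f_1,\dots,f_D)$ such that the functions $w_j(y)=F_{p_j}(z_I+\delta y)$ satisfy
\[
\|w_j-y^j\|_{C^3[-1,1]}\lesssim\frac\delta\rho,\qquad \|p_j\|\lesssim\frac{|\log\rho|}{\rho\,\delta_*^{\,j}} .
\]
Moreover, $p\mapsto(F_p,F_p',F_p'',F_p''')(z)$ maps $\cV$ onto $\R^4$ for every $0<z\le3z_0$.
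\end{lemm}

\begin{proof}
Let $g_0,g_1,\dots$ be the sequence
\[
v,\ v^2,\ v^3,\dots\quad\text{in case (I)},\qquad 1,\ v,\ v\log v,\ v^2,\ v^2\log v,\dots\quad\text{in case (II)}.
\]
The power of $v$ in $g_j$ is $k_j=j+1$ in case (I) and $k_j=\lceil j/2\rceil$ in case (II). The functions $g_0,\dots,g_j$ form a basis of solutions of an Euler equation of order $j+1$. Hence their Wronskian does not vanish for $v>0$.

A dense subspace of $\cX$ has the same image as $\cX$ under a continuous linear map to a finite-dimensional space. So for large $D$ the space $\cV$ contains, for each $j<2R$, an element whose $(2R+1)$-jets in Definition \ref{defbranch} are those of $g_j(z)$. With $z=\rho v$ we have $z^k\log z-(\log\rho)z^k=\rho^kv^k\log v$. We therefore obtain $q_j\in\cV$, with $\|q_j\|\lesssim|\log\rho|$, such that
\[
\rho^{-k_j}F_{q_j}(\rho v)=g_j(v)+O(\rho^{1/2})\quad\text{in }C^{2R+3}([1/2,4]).
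\]
For small $z_0$ the Wronskians of these functions remain bounded below. This gives the last assertion.

It also shows that some combination of the first $j+1$ of these functions, with bounded coefficients, has the same $j$-jet at $v_I=z_I/\rho$ as $(v-v_I)^j$. Let $p_j$ be $(\rho/\delta)^j$ times the corresponding combination of the $\rho^{-k_i}q_i$. Taylor's formula gives the estimate on $w_j$. Finally $\|p_j\|\lesssim(\rho/\delta)^j\rho^{-k_j}|\log\rho|$, which gives the stated bound in both cases.
\end{proof}

We now condition on the coefficients $s_k$ with $k>D$, and identify $\cV$ with $\R^D$. It suffices to prove the bound for Lebesgue almost every $s=(s_1,\dots,s_D)$ in a fixed ball $B$. We write $F$ for $F_f$, and we take $N$ large.

Cut each zone into $1/\kappa$ equal intervals, where $\kappa$ is a small constant, depending on $M$ and $R$, to be chosen below. Then cut repeatedly each interval into $M$ equal \emph{children}. We call all these half-open intervals \emph{grid intervals}. The region $z\le2N^{-1/2}$ contributes $O(N^{1/2})$ terms to the sum, so we only consider zones with $\rho\ge N^{-1/2}$. For a grid interval $I$ in such a zone we have, uniformly for $s\in B$,
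\begin{equation}\label{upper}
|F|+|F'|\lesssim\log N,\qquad |F''|\lesssim\delta_*^2/\delta^2\le1/\rho\qquad\text{on }2I .
\end{equation}

In the zone $Z_\rho$, put
\[
L=N\rho,\qquad H=\lceil N^{1/2}\rho\rceil .
\]
By Vaaler's theorem \cite{Va}, $\psi$ lies between two trigonometric polynomials of degree $H$, whose constant terms are $O(1/H)$ and whose $h$-th coefficients are $O(1/|h|)$. The constant terms contribute $O(L/H)=O(N^{1/2})$. Replacing the range $\lambda J$ by $NJ$ changes only $O(1)$ terms. We are thus reduced to bounding $O(\log^2N)$ sums
\begin{equation}\label{E}
E_I(\lambda)=\sum_{K\le h<2K}c_h\sum_{m\in NI}e\big(h\lambda F(m/\lambda)\big),\qquad |c_h|\le1/K ,
\end{equation}
with $I=J\cap Z_\rho$. Here $K\le H$ is a power of $2$, so $K^2\lesssim L$. The coefficients $c_h$ absorb the factors $e(h\beta_N)$. They depend neither on $s$ nor on $\lambda\in[N,N+1]$.

\begin{defi}
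For a grid interval $I$ of length $\delta$, put $\gamma=\inf_{2I}|F''|$. We call $I$ \emph{regular} if $\gamma>0$ and $\delta\sup_{2I}|F'''|\le\gamma/2$. We call it \emph{active} if it is regular and $K\gamma\delta^2\ge1$.
\end{defi}

These notions depend on $s$. On a regular interval $\gamma\le|F''|\le2\gamma$, and its children are regular. If $I$ is active, then \eqref{upper} and $K\le H$ give
\begin{equation}\label{active}
K\delta_*^2\gtrsim1,\qquad \delta\gtrsim N^{-1/4},\qquad \gamma\delta\lesssim1 .
\end{equation}

\subsection{A multilinear mean square}

\begin{prop}\label{mean}
Let $I\subset Z_\rho$ be a grid interval of length $\delta$. Let $I_1,\dots,I_r$ be pairwise non-adjacent children of $I$, with $2\le r\le R$. Let $G$ be the set of $s\in B$ for which $I$ is active. Then
\[
\int_G\ \sup_{N\le\lambda\le N+1}\ \prod_{i=1}^r|E_{I_i}(\lambda)|^2\,ds
\ \lesssim\ N^{3r\eta}\,K\Big(\frac{N\delta}K\Big)^r\ \prod_{j=0}^{2r-1}\Big(1+\frac1{L\delta_*^{\,j}}\Big).
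\]
\end{prop}

\begin{proof}
We may assume that $G$ is not empty, so that \eqref{active} holds.

\emph{1. The supremum.} For $P=\prod_iE_{I_i}$ we have
\[
\sup|P|^2\lesssim K\int_N^{N+1}\big(|P|^2+|P'/K|^2\big)\,d\lambda .
\]
Differentiating a term of \eqref{E} in $\lambda$ multiplies it by $2\pi ih\,(F-\xi F')(m/\lambda)$. Hence it suffices to fix $\lambda$ and to prove the bound, without the factor $K$, for $\int_GZ\,ds$. Here $Z=\prod_i|\tilde E_i|^2$, and $\tilde E_i$ is the sum $E_{I_i}$ with coefficients $O(1/K)$ and a weight $a_i(m/\lambda)$, where $a_i=1$ or $a_i=F-\xi F'$.

\emph{2. Small boxes.} With the $p_j$ of Lemma \ref{local}, put
\[
p(\sigma)=N^{\eta-1}\sum_{j=0}^{2r-1}\sigma_jp_j,\qquad \cB=p\big([-1,1]^{2r}\big).
\]
Choose $\vartheta\in C_0^\infty((-2,2)^{2r})$ with $\vartheta\geq0$, and $\vartheta\ge1$ on $[-1,1]^{2r}$. By translation invariance of Lebesgue measure,
\begin{equation}\label{boxes}
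\int_GZ\,ds\le\int_{G+\cB}\Big(\int\vartheta(\sigma)\,Z\big(s+p(\sigma)\big)\,d\sigma\Big)ds .
\end{equation}
The set $G+\cB$ is contained in the sum of a ball and $2r$ segments. So
\begin{equation}\label{cost}
{\rm vol}(G+\cB)\lesssim\prod_j\big(1+N^{\eta-1}\|p_j\|\big)\lesssim(N^\eta\log N)^{2r}\prod_j\Big(1+\frac1{L\delta_*^{\,j}}\Big).
\end{equation}
It remains to show that the inner integral in \eqref{boxes} is $O\big((N\delta/K)^r\log^{3r}N\big)$.

Adding an element of $3\cB$ to a point of $G$ changes $F''$ and $\delta F'''$ on $2I$ by $O(N^{\eta-1}\delta^{-2})$. This is $o(\gamma)$, because $\gamma\ge1/(K\delta^2)$ and $K\lesssim N^{1/2}$. Therefore, for fixed $s\in G+\cB$, there is $\gamma$ with $K\gamma\delta^2\geq1$ and $\gamma\delta\lesssim1$ such that, for all $\sigma$ in the support of $\vartheta$,
\begin{equation}\label{stable}
\gamma/2\le|F''|\le3\gamma,\qquad \delta|F'''|\le\gamma,\qquad |a_i|+\int_{2I}|a_i'|\lesssim\log N\qquad\text{on }2I .
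\end{equation}

\emph{3. The terms away from the diagonal.} Expand $Z(s+p(\sigma))$ as a sum over $(h_i,m_i,h_i',m_i')_{1\le i\le r}$. Let $y_i,y_i'$ be the coordinates of $m_i/\lambda$ and $m_i'/\lambda$ in $2I$, and put $w=(w_0,\dots,w_{2r-1})$. Since $F$ is linear in $f$, each term is a polynomial in $\sigma$ of degree at most $2$, multiplied by $e(N^{\eta-1}\lambda\,\sigma\cdot\Xi)$, where
\[
\Xi=\sum_i\big(h_iw(y_i)-h_i'w(y_i')\big)=\sum_i\Big((h_i-h_i')\,w(y_i)+h_i'(y_i-y_i')\,w[y_i,y_i']\Big).
\]
Here $w[y,y']$ is the divided difference. If $w_j=y^j$, the determinant of the $2r$ vectors $w(y_i)$, $w[y_i,y_i']$ is
\[
\pm\prod_{i<k}(y_i-y_k)(y_i-y_k')(y_i'-y_k)(y_i'-y_k') .
\]
Each factor has modulus at least $1/(2M)$, since the children are not adjacent. By Lemma \ref{local}, we can choose $\kappa$ so small that the determinant is also bounded below for the actual $w$. Hence
\[
|\Xi|\gtrsim\sum_i\big(|h_i-h_i'|+K|y_i-y_i'|\big).
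\]
Put $u_0=N^{1-\eta/2}\delta/K$. Unless
\begin{equation}\label{diag}
h_i=h_i'\quad\text{and}\quad|m_i-m_i'|\le u_0\qquad\text{for all }i,
\end{equation}
we have $N^\eta|\Xi|\gtrsim N^{\eta/2}$. The integral of such a term against $\vartheta$ is $O(N^{-\infty})$, and there are only $O(N^{4r})$ terms.

\emph{4. The terms near the diagonal.} Condition \eqref{diag} is a product of conditions, one for each $i$. So the remaining terms add up to $\int\vartheta\prod_iT_i\,d\sigma$, where
\[
|T_i|\lesssim\frac1{K^2}\sum_{K\le h<2K}\ \sum_{|u|\le u_0}\Big|\sum_m a_i\Big(\frac m\lambda\Big)a_i\Big(\frac{m+u}\lambda\Big)e\big(\Phi_{h,u}(m)\big)\Big| .
\]
The variable $m$ runs over an interval of length at most $N\delta$, and
\[
\Phi_{h,u}(m)=h\lambda\Big(F\Big(\frac m\lambda\Big)-F\Big(\frac{m+u}\lambda\Big)\Big).
\]
For $u\ne0$, \eqref{stable} shows that $|\Phi'_{h,u}|$ is comparable to $K\gamma|u|/N$, and that $\int|\Phi_{h,u}''|\lesssim K\gamma|u|/N$. Moreover $K\gamma u_0/N=N^{-\eta/2}\gamma\delta=o(1)$. So (A) applies. After a partial summation to remove the weights, we get for every $\sigma$
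\[
|T_i|\lesssim\frac{\log^2N}K\Big(N\delta+\sum_{1\le u\le u_0}\frac N{K\gamma u}\Big)\lesssim\frac{N\delta}K\log^3N ,
\]
because $K\gamma\delta\ge1$. Together with \eqref{boxes} and \eqref{cost}, this proves the proposition.
\end{proof}

\subsection{Large values}

\begin{lemm}\label{large}
For almost every $s\in B$, the following holds for all large $N$. Let $\rho\ge N^{-1/2}$ and $N^\eps\le K\le H$. If $I\subset Z_\rho$ is active and $I_1,\dots,I_R$ are pairwise non-adjacent children of $I$, then
\[
\min_{1\le i\le R}|E_{I_i}(\lambda)|\le N^{1/2+\eps}\qquad\text{for all }\lambda\in[N,N+1].
\]
\end{lemm}

\begin{proof}
Fix $N,\rho,K,I$ and the children, and assume that $I$ is active for some $s\in B$. Let $n\ge1$ be the least integer such that
\[
(K/\delta)^n\ge L ,
\]
and put $r=n+1$. Since $K\ge N^\eps$ and $L\le N$, we have $r\le R$.

We claim that $L\delta_*^{2n}\gtrsim1$. By \eqref{active}, $K\gtrsim\delta_*^{-2}$, and so $K/\delta\gtrsim\delta_*^{-3}$. If $n\le2$, then $L\gtrsim K^2\gtrsim\delta_*^{-4}$. If $n\ge3$, the minimality of $n$ gives
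\[
L>(K/\delta)^{n-1}\gtrsim\delta_*^{-3(n-1)}\ge\delta_*^{-2n}.
\]
This proves the claim.

So in the product over $j$ in Proposition \ref{mean}, only the last factor can be large. For that factor we have
\[
\Big(\frac\delta K\Big)^n\Big(1+\frac1{L\delta_*^{2n+1}}\Big)\le\frac1L\Big(1+\frac1{K^n\delta_*^{\,n+1}}\Big)\lesssim\frac1L ,
\]
since $\delta\le\delta_*$ and $\delta_*^{-(n+1)}\lesssim K^{(n+1)/2}\le K^n$.

Apply Chebyshev's inequality to $\prod_{i\le r}|E_{I_i}|^2$. The set of $s\in B$ for which $I$ is active and the conclusion fails has measure
\[
\lesssim N^{-r(1+2\eps)}\,N^{3r\eta}\,N^r\,\frac\delta L=N^{-1-r\eps}\,\frac\delta\rho\le N^{-1-2\eps}\,\frac\delta\rho .
\]
The zone contains $\rho/\delta$ grid intervals of length $\delta$, and each has a bounded number of choices of children. There are $O(\log^3N)$ values of $(\rho,K,\delta)$. The total measure is $O(N^{-1-2\eps}\log^3N)$, which is summable in $N$. The Borel-Cantelli lemma concludes the proof.
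\end{proof}

\subsection{Proof of Theorem \ref{saw}}

Almost every $s$ has the following three properties.
\begin{enumerate}
\item $F''(0)\ne0$ in case (I), and $a_f(0)\ne0$ in case (II).
\item The zeros of $F''$ in $0<z\le3z_0$ are simple.
\item At each of these zeros, the slope $\alpha=F'$ satisfies $\|h\alpha\|\gtrsim h^{-1-\eta}$ for all $h\ge1$.
\end{enumerate}
The first property excludes an affine hyperplane. The second follows from the last assertion of Lemma \ref{local}, since $F''=F'''=0$ defines a submanifold of codimension $2$ in the variables $(s,z)$. For the third, a simple zero depends smoothly on $s$, and the differential of the slope at this zero is $\partial_sF'\ne0$. Almost every real number satisfies the Diophantine condition, so the third property follows.

Fix an $s$ with these properties for which Lemma \ref{large} holds. Constants may now depend on $s$. By properties 1 and 2 the set $\Sigma$ of zeros of $F''$ is finite. Also, there is a constant $\kappa'>0$ such that every grid interval with $\delta\le\kappa'\min(\rho,{\rm dist}(I,\Sigma))$ is regular.

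\emph{Near the inflection points.} Consider the points within $K^{-1}N^{-\eta}$ of a point of $\Sigma$. There
\[
hF'(m/\lambda)=h\alpha+O(K^{-1}N^{-2\eta}),
\]
so $\|hF'(m/\lambda)\|\gtrsim K^{-1-\eta}$. The function $F'$ is monotone on each side of the zero. By (A), these points contribute $O(K^{1+\eta})=O(N^{1/2+\eta})$ to \eqref{E}.

\emph{Away from them.} A Whitney decomposition splits the rest of $J\cap Z_\rho$ into $O(\log N)$ regular grid intervals of length at least $N^{-2/3}$, and $O(1)$ intervals of length $O(N^{-2/3})$. The latter contribute $O(N^{1/3})$. On each of the former, and on all its descendants, $K\gamma\gtrsim N^{-\eta}$. So (B) gives
\begin{equation}\label{vdc}
|E_I(\lambda)|\lesssim N^{1/2}\big(\delta(K\gamma)^{1/2}+N^{\eta/2}\big).
\end{equation}
Since $\gamma\delta^2\lesssim1$, this is $O(N^{1/2+\eps})$ when $K<N^\eps$. It is also $O(N^{1/2+\eps})$ when $I$ is not active.

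\emph{The descent.} Let $K\ge N^\eps$, let $I$ be active, and fix $\lambda$. Call a child $I'$ \emph{large} if $|E_{I'}|\ge|E_I|/(2M)$.

If there are at least $2R$ large children, then $R$ of them are pairwise non-adjacent. Lemma \ref{large} then gives $|E_I|\le2MN^{1/2+\eps}$.

If there are fewer, the other children contribute at most $|E_I|/2$. Hence $|E_I|\le4R|E_{I'}|$ for some child $I'$. We repeat the argument with $I'$ if it is active, and use \eqref{vdc} if it is not. By \eqref{active} there are at most $\log N/\log M$ such steps. They cost a factor at most $(4R)^{\log N/\log M}\le N^\eta$.

In all cases $|E_I|\lesssim N^{1/2+\eps+\eta}$. Summing over the intervals, the values of $K$ and the zones gives $O(N^{1/2+2\eps})$. Letting $\eps$ tend to $0$ along a sequence proves the theorem. \qed

\section{Semi-classics}

We now derive the Main Theorem from Theorem \ref{saw}. Put
\[
D_x=-i\varphi^{-1}\partial_x,\qquad D_y=-i\chi^{-1}\partial_y .
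\]
By the min-max principle, $\cN(\lambda)$ is the number of non-positive eigenvalues of $D_x^2+D_y^2-\lambda^2(U+V)$. Write $-\lambda^2c_i^U$ for the eigenvalues of $D_x^2-\lambda^2U$, and $\lambda^2c_j^V$ for those of $D_y^2-\lambda^2V$. Then
\begin{equation}\label{pairs}
\cN(\lambda)=\#\{(i,j):c_j^V\le c_i^U\}.
\end{equation}
Let $n_U(c)=\#\{i:c_i^U\ge c\}$ and $n_V(c)=\#\{j:c_j^V\le c\}$.

\subsection{Uniform Bohr-Sommerfeld rules}

We need the quantization rules up to a distance of order $1/\lambda$ from the critical values. This is the range in which Stirling's formula connects the singular rules of \cite{CP,CV} to the regular ones; see also \cite{KMS}. We give the argument for the uniform version used here.

\begin{lemm}\label{BS}
Let $c$ stay in a compact set, and let $d$ be its distance to the critical values of $U$. There is $C$ such that, if $\theta=C/(\lambda d)\le1$, then $n_U(c)$ lies between the two numbers
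\[
2\Big\lfloor\frac{\lambda Y(c)}{2\pi}\pm\theta\Big\rfloor+1\quad\text{if }c<\min U,\qquad
\sum_W\Big\lfloor\frac{\lambda Y_W(c)}\pi+\frac12\pm\theta\Big\rfloor\quad\text{if }c>\min U .
\]
For all $c$ in the compact set, $n_U(c)=\lambda Y(c)/\pi+O(\log\lambda)$. The same statements hold for $n_V$ and $X$.
\end{lemm}

\begin{proof}
Use the coordinate $dt=\varphi\,dx$, and put $Q=U-c$. We count the non-positive eigenvalues of $-\partial_t^2-\lambda^2Q$ by means of the solutions of $u''+\lambda^2Qu=0$.

At a zero $t_0$ of $Q$ put $\mu=|Q'(t_0)|$. Since $U$ is a Morse function, $\mu^2\gtrsim d$. On the interval $|t-t_0|\le\kappa_0\mu$, with $\kappa_0$ a small constant, the substitution $t=t_0+\mu y$ gives
\[
u_{yy}+(\lambda\mu^2)^2q(y)u=0 ,
\]
where $q$ is bounded in $C^\infty$ and $|q'|\ge1/2$. The Airy approximation \cite[Ch.~11]{Ol} therefore holds there with relative error $O(1/(\lambda d))$.

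Outside these intervals we have $|Q|\gtrsim1$, except in the Morse charts of the critical points. In such a chart $Q=Q_0\pm y^2$, with $|Q_0|\ge d$, and $|Q|\gtrsim|Q_0|+y^2$ outside the intervals. Hence, over their complement,
\[
\int\big(|Q''||Q|^{-3/2}+Q'^2|Q|^{-5/2}\big)\,dt=O(1/d).
\]
By Olver's error bounds \cite[Ch.~6]{Ol}, the Liouville-Green approximations hold there with relative error $O(1/(\lambda d))$ as well.

If $c<\min U$, the Pr\"ufer angle $\arctan(\lambda\sqrt Q\,u/u')$ of every real solution increases over one period by $\lambda Y+O(1/(\lambda d))$. Number the periodic eigenvalues from $0$. The eigenfunctions of index $2k-1$ and $2k$ have $2k$ zeros, so Sturm comparison gives the first formula.

If $c>\min U$, cut the circle at a minimum point of $Q$ in each component of $\{Q<0\}$, and use Dirichlet-Neumann bracketing. Each piece contains one well $W$. The integral of $\lambda\sqrt{|Q|}$ from an end of the piece to the well is $\gtrsim\lambda d$. So, for either boundary condition, the solution starting at that end agrees near the turning point with the recessive Airy solution, up to a relative error $O(1/(\lambda d))$. Inside $W$ its Pr\"ufer angle is
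\[
\frac\pi4+\lambda\int\sqrt Q\,dt+O(1/(\lambda d)),
\]
the integral being taken from the turning point. At a maximum point of $Q$ in $W$, the angles coming from the two ends add up to $\lambda Y_W+\pi/2+O(1/(\lambda d))$. The number of non-positive eigenvalues on the piece is the integer part of this sum divided by $\pi$. This is the second formula.

Finally, $n_U$ is monotone, and $Y$ varies by $O(\lambda^{-1}\log\lambda)$ over an interval of length $O(1/\lambda)$, by Proposition \ref{branch} and its proof. This gives the estimate for all $c$.
\end{proof}

\subsection{The upper bound}

Fix a compact interval in $(-\min V,\min U)$ with non-empty interior. For large $\lambda$ we can choose $c_0$ in it such that
\[
a=\frac{\lambda X(c_0)}{2\pi},\qquad b=\frac{\lambda Y(c_0)}{2\pi}
\]
satisfy $\|a\|\ge1/10$ and $\|b\|\ge1/10$. Indeed, each of these two conditions excludes a proportion of the interval that tends to $1/5$. By \eqref{pairs},
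\begin{equation}\label{split}
\cN(\lambda)=\sum_{c_j^V>c_0}n_U(c_j^V)+\sum_{c_i^U<c_0}n_V(c_i^U)+n_U(c_0)\,n_V(c_0).
\end{equation}
By Lemma \ref{BS}, the last term is
\begin{equation}\label{corner}
4\big(a-\psi(a)\big)\big(b-\psi(b)\big)=4ab-4b\,\psi(a)-4a\,\psi(b)+O(1).
\end{equation}

Consider the first sum in \eqref{split}. Only the values $c_j^V\le\max U$ contribute, and they stay away from the critical levels of $V$. By Lemma \ref{BS} they come in pairs, one pair for each integer $m>a$, with
\[
c_j^V=c(m/\lambda)+O(\lambda^{-2}).
\]
Put $y(t)=\lambda Y(c(t/\lambda))/\pi$. We compare $n_U(c_j^V)$ with $y(m)$. Let $N=\lfloor\lambda\rfloor$.

There are $O(N^{1/2}\log N)$ integers $m$ for which $c(m/\lambda)$ is within $N^{-1/2}\log N$ of a critical value of $U$. For each of them $n_U(c_j^V)-y(m)=O(\log N)$.

For the other $m$, and for large $N$, the bounds of Lemma \ref{BS} for $n_U(c_j^V)$ hold with $c(m/\lambda)$ in place of $c_j^V$ and with $N^{-1/2}$ in place of $\theta$. Write $\lfloor t\rfloor=t-\frac12-\psi(t)$. The sum of the differences $n_U(c_j^V)-y(m)$ is then bounded above and below, up to $O(N^{1/2})$, by combinations of a bounded number of sums
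\[
\sum_{m\in\lambda J}\psi\big(\lambda F(m/\lambda)+\beta\pm N^{-1/2}\big).
\]
Here $(F,\beta)$ is either $(Y/2\pi,0)$ or $(Y_W/\pi,1/2)$, with the actions regarded as functions of $\xi$.

Condition on $\chi$. By Proposition \ref{branch}, these functions $F$ belong to a finite list of branches in the variable $\varphi$. By Theorem \ref{saw}, the sums are almost surely $O(\lambda^{1/2+\eps})$. Hence
\[
\sum_{c_j^V>c_0}n_U(c_j^V)=2\sum_{m>a}y(m)+O(\lambda^{1/2+\eps}).
\]

The function $y$ is continuous, vanishes for large $t$, and satisfies $y(a)=2b$. Euler's summation formula gives
\[
\sum_{m>a}y(m)=\int_a^\infty y\,dt+2b\,\psi(a)+\int_a^\infty\psi\,y'\,dt .
\]
The last integral is $O(\log\lambda)$. To see this, let $\tau$ be the distance from $t$ to the finitely many singular points of $y$. Then $y'=O(\log\lambda+|\log\tau|)$ and $y''=O(1/\tau)$. We estimate directly where $\tau\le1$, and integrate by parts elsewhere. Thus
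\[
\sum_{c_j^V>c_0}n_U(c_j^V)=\frac{\lambda^2}{\pi^2}\int_{c>c_0}Y\,dX+4b\,\psi(a)+O(\lambda^{1/2+\eps}).
\]
Exchanging the roles of $x$ and $y$, we get almost surely
\[
\sum_{c_i^U<c_0}n_V(c_i^U)=-\frac{\lambda^2}{\pi^2}\int_{c<c_0}X\,dY+4a\,\psi(b)+O(\lambda^{1/2+\eps}).
\]
When these two formulas are added to \eqref{corner}, the terms of order $\lambda$ cancel. Since $4ab=\lambda^2X(c_0)Y(c_0)/\pi^2$, an integration by parts gives
\[
\cN(\lambda)=\frac{\lambda^2}{\pi^2}\int_\R Y\,dX+O(\lambda^{1/2+\eps}).
\]
Finally,
\[
\int_\R Y\,dX=\iint\Big(\int_{-V(y)}^{U(x)}\frac{\sqrt{U-c}}{2\sqrt{V+c}}\,dc\Big)\varphi\chi\,dx\,dy=\frac\pi4\,{\rm Area}(\T^2,g).
\]
This proves the upper bound of the Main Theorem.

\subsection{The lower bound}

By Lemma \ref{length}, almost surely the fixed set of the geodesic flow at time $\ell$ consists of the four tori of level $c_1$. It is clean, because $(X+Y)''(c_1)\ne0$. Each torus is the graph of a closed 1-form of norm one. Its geodesics therefore minimize length in their homotopy class, and have Morse index $0$.

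We apply the trace formula of Duistermaat and Guillemin \cite[Theorem 4.5]{DG}. In it, a clean component of dimension $k$ in the unit cotangent bundle contributes a term of order $\lambda^{(k-1)/2}$, with a positive amplitude and a phase determined by $k$, the length and the Morse index. So the four contributions add up. Let $\varrho$ be a Schwartz function whose Fourier transform is supported near $\ell$ and does not vanish at $\ell$. Then
\[
\Big|\int\varrho(\lambda-\mu)\,d\cN(\mu)\Big|\sim C\lambda^{1/2},\qquad C>0 .
\]
Since $\hat\varrho$ vanishes near $0$, the integral equals $\int_0^\infty\varrho'(\lambda-\mu)\cR(\mu)\,d\mu+O(\lambda^{-\infty})$. It would be $o(\lambda^{1/2})$ if $\cR(\lambda)$ were $o(\lambda^{1/2})$. This completes the proof of the Main Theorem. \qed

\section{Examples}

\subsection{Lattice points under a curve}

The identity map of $C^\infty([0,1])$ is a branch, of type (I) at every point. Theorem \ref{saw} therefore gives the following.

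\begin{coro}
For a random element $f$ of $C^\infty([0,1])$, almost surely
\[
\sum_{0\le m\le\lambda}\psi\big(\lambda f(m/\lambda)\big)=O(\lambda^{1/2+\eps})\qquad\text{for every }\eps>0 .
\]
\end{coro}

Hardy's conjecture is equivalent to this bound for the arc $\sqrt{1-\xi^2}$, $0\le\xi\le1/\sqrt2$. The corollary shows that it holds for almost every smooth perturbation of that arc. No assumption on the curvature is required.

\subsection{Analytic tori}

Take $U=2+\cos x$, $V=2+\cos y$, and
\[
\varphi(x)=1+\frac18\Big(s_0+\sum_{k\ge1}2^{-k}(s_k\cos kx+s_k'\sin kx)\Big),
\]
with independent coefficients, uniformly distributed in $[-1,1]$. Let $\chi$ be an independent copy of $\varphi$. The metrics \eqref{metric} are then real analytic and have hyperbolic closed geodesics. For almost all of them the exponent of the Weyl remainder is exactly $1/2$.

The law in this example has compact support, and the term $f_0$ of a random element is arbitrary. Hence, for any Morse functions $U,V$ with $U+V>0$, the pairs $(\varphi,\chi)$ for which the conclusion of the Main Theorem fails form a shy subset of $C^\infty(\T)^2$ in the sense of \cite{HSY}.

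\subsection{Cases that remain open}

The dimension $D$ in Lemma \ref{local} grows as $\eps$ tends to $0$. So the method does not reach the exponent $1/2+\eps$ in a fixed finite-dimensional family, such as flat tori or ellipsoids. It says nothing about any specified metric, and in particular nothing about the circle problem itself.

Surfaces of revolution are not covered either. Their action curve is symmetric at the torus of meridians, so only half of its Taylor coefficients there are free. The count made in Lemma \ref{large} is then insufficient.

\begin{thebibliography}{99}

\bibitem{BKS} P.~Bleher, D.~Kosygin and Ya.~Sinai. Distribution of energy levels of quantum free particle on the Liouville surface and trace formulae. \emph{Commun. Math. Phys.}, 170:375--403, 1995.

\bibitem{BG} J.~Bourgain and L.~Guth. Bounds on oscillatory integral operators based on multilinear estimates. \emph{Geom. Funct. Anal.}, 21:1239--1295, 2011.

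\bibitem{CdV77} Y.~Colin de Verdi\`ere. Nombre de points entiers dans une famille homoth\'etique de domaines de $\R^n$. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 10:559--575, 1977.

\bibitem{CdV80} Y.~Colin de Verdi\`ere. Spectre conjoint d'op\'erateurs pseudo-diff\'erentiels qui commutent II. \emph{Math. Z.}, 171:51--73, 1980.

\bibitem{CP} Y.~Colin de Verdi\`ere and B.~Parisse. Singular Bohr-Sommerfeld rules. \emph{Commun. Math. Phys.}, 205:459--500, 1999.

\bibitem{CV} Y.~Colin de Verdi\`ere and S.~V\~u Ng\d{o}c. Singular Bohr-Sommerfeld rules for 2D integrable systems. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 36:1--55, 2003.

\bibitem{DG} J.J.~Duistermaat and V.~Guillemin. The spectrum of positive elliptic operators and periodic bicharacteristics. \emph{Invent. Math.}, 29:39--79, 1975.

\bibitem{GK} S.W.~Graham and G.~Kolesnik. \emph{Van der Corput's Method of Exponential Sums}. Cambridge University Press, 1991.

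\bibitem{HKLV} J.~Henheik, V.~Kaloshin, Y.~Li and A.~Vig. Spectral rigidity of two-dimensional Liouville tori. arXiv:2511.10398.

\bibitem{HSY} B.~Hunt, T.~Sauer and J.~Yorke. Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. \emph{Bull. Amer. Math. Soc.}, 27:217--238, 1992.

\bibitem{Hu} M.N.~Huxley. Exponential sums and lattice points III. \emph{Proc. London Math. Soc.}, 87:591--609, 2003.

\bibitem{Ke} D.G.~Kendall. On the number of lattice points inside a random oval. \emph{Quart. J. Math. Oxford}, 19:1--26, 1948.

\bibitem{KMS} D.~Kosygin, A.~Minasov and Ya.~Sinai. Statistical properties of the spectra of Laplace-Beltrami operators on Liouville surfaces. \emph{Russian Math. Surveys}, 48(4):1--142, 1993.

\bibitem{La} H.~Lapointe. A remainder estimate for Weyl's law on Liouville tori. In \emph{Spectrum and Dynamics}, CRM Proc. Lecture Notes 52. AMS, 2010.

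\bibitem{LY} X.~Li and X.~Yang. An improvement on Gauss's circle problem and Dirichlet's divisor problem. arXiv:2308.14859.

\bibitem{Ma} P.~Major. Poisson law for the number of lattice points in a random strip with finite area. \emph{Probab. Theory Related Fields}, 92:423--464, 1992.

\bibitem{Ol} F.W.J.~Olver. \emph{Asymptotics and Special Functions}. Academic Press, 1974.

\bibitem{PT} Y.~Petridis and J.~Toth. The remainder in Weyl's law for random two-dimensional flat tori. \emph{Geom. Funct. Anal.}, 12:756--775, 2002.

\bibitem{Sc} S.~Schlie. On the randomized lattice-point count problem. arXiv:2611.16769.

\bibitem{Si} Ya.~Sinai. Poisson distribution in a geometric problem. In \emph{Dynamical Systems and Statistical Mechanics}, Adv. Soviet Math. 3. AMS, 1991.

\bibitem{Va} J.D.~Vaaler. Some extremal functions in Fourier analysis. \emph{Bull. Amer. Math. Soc.}, 12:183--216, 1985.

\end{thebibliography}

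\end{document}
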